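\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{const}[subsection]{Construction}
\newtheorem{rmk}[subsection]{Remark}
\newtheorem{question}[subsection]{Question}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sH}{\mathcal H}
\newcommand{\sX}{\mathcal X}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\bH}{\mathbf H}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\dR}{\mathrm{dR}}
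\newcommand{\crys}{\mathrm{crys}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\length}{length}

\title{An integral Hyodo--Kato inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mathfrak X$ be a proper semistable formal scheme over $W(k)$. In a given degree, let $a$ and $b$ be the lengths of the torsion in its Hyodo--Kato cohomology and in its log de Rham cohomology. We prove that $b\leq a+v_p(a!)$, with no restriction on the degree or the dimension, and we give a version over every ramified base. For log prismatic $F$-crystals we determine all the pairs $(a,b)$ that occur, and the bound is attained. We also construct projective semistable schemes with $a-b$ arbitrarily large. Hence the inequality cannot be strengthened to the integral isomorphism announced by Binda and Saito.
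\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Hyodo--Kato torsion and a question of \v Cesnavi\v cius and Koshikawa}
Let $K$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$. Let $\pi$ be a uniformizer, $e$ the absolute ramification index, and $v_p$ the valuation with $v_p(p)=1$. Put $W=W(k)$, with Frobenius $\sigma$. We write $\OK^\pi$, $W^0$ and $k^0$ for the pre-log rings given by $\N\ni1\mapsto\pi$, $1\mapsto 0$ and $1\mapsto0$.

Let $\fX$ be a proper log smooth $p$-adic formal scheme over $\OK^\pi$ whose reduction modulo $p$ is of Cartier type, for instance a proper semistable formal scheme. Let $X$ be its special fiber over $k^0$, and put
\[
R\Gamma_{\HK}(\fX)=R\Gamma_{\crys}(X/W^0).
\]
The theorem of Hyodo and Kato \cite[Theorem 5.1]{HK} identifies this complex with the log de Rham cohomology of $\fX$ after tensoring with $K$. In particular the two theories have the same Betti numbers. We are concerned with their torsion. Let $\ell^i_{\HK}$ be the $W$-length of the torsion of $H^i_{\HK}(\fX)$, and let $\ell^i_{\dR}$ be the $\OK$-length of the torsion of $H^i_{\dR}(\fX/\OK^\pi)$.

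In the semistable case, \v Cesnavi\v cius and Koshikawa showed that these lengths vanish simultaneously and that each of them bounds the torsion in \'etale cohomology \cite[\S7]{CK}. They asked whether $\ell^i_{\dR}$ can differ from $e\,\ell^i_{\HK}$ \cite[Question 7.13]{CK}. When $ei<p-1$, both lengths are governed by \'etale cohomology \cite[Theorem 10]{KY}. For smooth $\fX$, equality holds if $e\leq p-1$, by Berthelot's comparison theorem. Abhinandan and Youcis gave smooth examples where it fails, and conjectured that
\begin{equation}\label{eq:alpha}
\ell^i_{\HK}\leq\ell^i_{\dR}\leq e\,\ell^i_{\HK}
\end{equation}
for all smooth $\fX$ \cite[Conjecture $\alpha$]{AY}.

For $m\geq0$, let $\fX^{(m)}$ be the base change of $\fX\otimes\OK/p$ along the $m$-th power of the log Frobenius of $\OK^\pi/p$, and put
\[
R\Gamma^{(m)}_{\dR}(\fX)=R\Gamma_{\crys}(\fX^{(m)}/\OK^\pi).
\]
For $m=0$ this is log de Rham cohomology \cite[Theorem 6.4]{Kato}. Let $\ell^{i,(m)}_{\dR}$ be the length of its torsion in degree $i$. Binda and Saito recently announced that this complex is a base change of $R\Gamma_{\HK}(\fX)$ as soon as $e\leq p^m$ \cite[Theorem 1.1]{BS}. This would give $\ell^{i,(m)}_{\dR}=e\,\ell^i_{\HK}$, and in particular \eqref{eq:alpha} for semistable schemes over $W$. We will see that this equality is false. Our aim is to find the relation which holds in its place.

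\subsection*{The main results}
The argument of Hyodo and Kato gives an isogeny whose denominators grow with the degree. Our main result is a comparison of torsion in which neither the degree nor the dimension appears.

\begin{thm}[Proposition \ref{prop:geom} and Theorem \ref{thm:ineq}]\label{thm:A}
Let $\fX$ be as above and let $i,m\geq0$. Write
\[
H^i_{\HK}(\fX)_{\tors}\simeq\bigoplus_{j=1}^{r}W/p^{a_j},\qquad
H^i\bigl(R\Gamma^{(m)}_{\dR}(\fX)\bigr)_{\tors}\simeq\bigoplus_{j=1}^{r'}\OK/\pi^{b_j},
\]
with positive exponents in non-decreasing order. Then $r=r'$. For $s\leq r$, the partial sums $A_s=a_1+\dots+a_s$ and $B_s=b_1+\dots+b_s$ satisfy
\begin{equation}\label{eq:main}
B_s\ \leq\ e\Bigl(A_s+v_p\bigl(\lfloor eA_s/p^m\rfloor!\bigr)\Bigr).
\end{equation}
In particular $\ell^i_{\dR}\leq e\bigl(1+\frac{e}{p-1}\bigr)\ell^i_{\HK}$, and if $\OK=W$ then
\[
\ell^i_{\dR}\ \leq\ \ell^i_{\HK}+v_p\bigl(\ell^i_{\HK}!\bigr)\ \leq\ \frac{p}{p-1}\,\ell^i_{\HK}.
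\]
\end{thm}

The introduction of \cite{BS} asks for an integral comparison with coefficients in log prismatic crystals. Our proof applies to every perfect $F$-crystal on the absolute log prismatic site of $\OK^\pi$. Over $W$ it gives a complete description of the possible lengths.

\begin{thm}[\S\ref{sec:crystals}]\label{thm:B}
Let $\OK=W$ and $\pi=p$, and let $a,b\geq0$ be integers. The following are equivalent.
\begin{enumerate}
\item There is a perfect log prismatic $F$-crystal on $\OK^\pi$ whose Hyodo--Kato and de Rham specializations have torsion of lengths $a$ and $b$ in some degree.
\item Either $a=b$, or $\min(a,b)\geq p$ and $b\leq a+v_p(a!)$.
\end{enumerate}
\end{thm}

Thus the bound is attained for every $a$, and for $F$-crystals there is no bound in the opposite direction. The asymmetry between the two theories is already visible with constant coefficients, and no fixed number of Frobenius twists removes it.

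\begin{thm}[\S\ref{sec:example}]\label{thm:C}
Assume that $k$ is algebraically closed. For all $m\geq0$ and $\delta\geq1$ there is a projective semistable scheme $\fX$ over $\OK$, of some relative dimension $d$, such that
\[
\ell^{d,(m)}_{\dR}\ \leq\ e\,\ell^d_{\HK}-\delta .
\]
\end{thm}

Taking $e=1$ and $m=0$, we see that the question of \v Cesnavi\v cius and Koshikawa has a positive answer over $W$ itself, and that the first inequality in \eqref{eq:alpha} does not extend to semistable schemes. Theorem \ref{thm:C} contradicts \cite[Theorem 1.1]{BS}. We indicate in Remark \ref{rmk:gap} where we think the argument given there fails. No result of \cite{BS} is used below.

Let us explain the proof of Theorem \ref{thm:A} for $\OK=W$ and $m=0$. Log prismatic cohomology gives a perfect complex on the open unit disc with coordinate $u$. Its fiber at $u=0$ is Hyodo--Kato cohomology, and its fiber at $u=p^p$ is de Rham cohomology. The crystal structure does not connect these two points, since a logarithmic connection can only rotate the disc. It does show that the complex is constant on a divided power disc around $p^p$. A minor of a differential which is small on this whole disc must have many zeros near $p^p$, and by Jensen's formula it is then small at the origin. The origin is fixed by the rotations, so the argument cannot be reversed.

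The schemes of Theorem \ref{thm:C} are Kuga--Sato varieties over an elliptic curve. They come from sections of a large tensor power of the Gauss--Manin connection on a modular curve which are horizontal modulo a high power of $p$ and vanish to order exactly $p$ at a cusp.

\subsection*{Questions and related works}
We prove that the upper bound is optimal only for $F$-crystals. With constant coefficients we leave the following open.

\begin{question}
Is there a proper semistable formal scheme over $W$ with $\ell^i_{\dR}>\ell^i_{\HK}$? Does every pair in Theorem \ref{thm:B} come from such a formal scheme?
\end{question}

The dependence of log crystalline cohomology on the lift of the log point was studied by Ogus \cite{Ogus}, in connection with Christol's transfer theorem. In the good reduction case, the description of crystalline and twisted de Rham cohomology as fibers of one Breuil--Kisin complex is the starting point of \cite{AY}. Our use of ideals of $W[[u]]$ to measure torsion is close in spirit to the work of Li--Liu \cite{LL} and Gabber--Li \cite{GL}. In \S\ref{sec:example} we use the horizontality of $p$-power symmetric powers. Frobenius twists inside symmetric powers also underlie Petrov's examples \cite{Petrov}.

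\section{Log Breuil--Kisin cohomology (after Koshikawa and Yao)}

Let $\fS=W[[u]]$, with the Frobenius $\phi$ which extends $\sigma$ and sends $u$ to $u^p$. Let $E$ be the Eisenstein polynomial of $\pi$. The chart $\N\ni1\mapsto u$ makes $(\fS,(E))$ a pre-log prism in the sense of \cite{Kos}. All charts below have $\delta_{\log}=0$.

\begin{const}\label{const:B}
Let $B$ be the $p$-adic completion of
\[
W\Bigl[u,\ \frac{u^{en}}{n!},\ \frac{z^n}{n!}\ :\ n\geq1\Bigr]\subset W[1/p][u,z].
\]
It is a $p$-torsion free local ring. It has a Frobenius lift with $\phi(u)=u^p$ and $\phi(1+z)=(1+z)^p$. We regard $(B,(p))$ as a pre-log prism by means of
\[
\N\oplus\Z\to B,\qquad (n,j)\mapsto u^{pn}(1+z)^{pj}.
\]
Consider the two $\sigma$-linear ring maps
\[
f_0,f_1\colon\fS\to B,\qquad f_0(u)=u^p,\quad f_1(u)=u^p(1+z)^p,
\]
with the maps of monoids $1\mapsto(1,0)$ and $1\mapsto(1,1)$. Since $u^{ep}/p$ lies in the maximal ideal of $B$, each $f_j(E)$ is $p$ times a unit. So $f_0$ and $f_1$ are maps of pre-log prisms. As $(1+z)^p\equiv1 \bmod pB$, they induce the \emph{same} morphism from the log scheme $\Spec(B/p)$ to $\Spec(\OK^\pi)$.
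\end{const}

\begin{defn}\label{def:adm}
A perfect complex $\fM$ over $\fS$ is \emph{admissible} if
\begin{enumerate}
\item[(a)] every $H^i(\fM)[1/p]$ is a free $\fS[1/p]$-module, and
\item[(b)] the derived base changes $f_0^*\fM$ and $f_1^*\fM$ are isomorphic.
\end{enumerate}
We write $\fM_{\HK}$ for the derived base change of $\fM$ along the $\sigma$-linear map $\fS\to W$ with $u\mapsto0$. We write $\fM^{(m)}_{\dR}$ for the derived base change along the $\sigma^{m+1}$-linear map $\fS\to\OK$ with $u\mapsto\pi^{p^{m+1}}$.
\end{defn}

\begin{rmk}\label{rmk:betti}
By (a), the complexes $\fM_{\HK}$ and $\fM_{\dR}^{(m)}$ have the same Betti numbers. Condition (a) holds whenever $\phi^*\fM[1/E]\simeq\fM[1/E]$. Indeed $\phi$ is flat, so each $H^i(\fM)$ is then a Breuil--Kisin module, and \cite[Proposition 4.3]{BMS} applies.
\end{rmk}

We recall from \cite[Theorem 2]{KY} the properties of log prismatic cohomology that we need. Let $(A,I)$ be a bounded pre-log prism with integral monoid. Let $Y$ be a quasi-compact and quasi-separated log smooth formal scheme over $A/I$ whose reduction modulo $p$ is of Cartier type.
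\begin{enumerate}
\item[(P1)] The Hodge--Tate cohomology sheaves of $Y$ are twists of the $\omega^j_{Y/(A/I)}$.
\item[(P2)] $R\Gamma_{\Delta}(Y/A)$ commutes with completed base change along maps of such pre-log prisms.
\item[(P3)] If $I=(p)$, then $R\Gamma_{\Delta}(Y/A)\widehat\otimes^{\mathbb L}_{A,\phi}A\simeq R\Gamma_{\crys}(Y/A)$.
\item[(P4)] $R\Gamma_{\Delta}(Y/A)\widehat\otimes^{\mathbb L}_{A,\phi}A/I$ is the log de Rham cohomology of $Y$.
\item[(P5)] The linearized Frobenius of $R\Gamma_\Delta(Y/A)$ is invertible after inverting $I$.
\end{enumerate}

\begin{prop}\label{prop:geom}
Let $\fX$ be as in the introduction. Then $\fM=R\Gamma_\Delta(\fX/\fS)$ is admissible, and
\[
\fM_{\HK}\simeq R\Gamma_{\HK}(\fX),\qquad \fM^{(m)}_{\dR}\simeq R\Gamma^{(m)}_{\dR}(\fX).
\]
\end{prop}

\begin{proof}
The complex $\fM$ is perfect by (P1) and properness. Condition (a) follows from (P5) and Remark \ref{rmk:betti}. Let $Y$ be the base change of $\fX$ to $B/p$. By Construction \ref{const:B}, it does not matter whether we use $f_0$ or $f_1$ to form it. Hence (P2) gives
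\[
f_0^*\fM\simeq R\Gamma_\Delta(Y/B)\simeq f_1^*\fM,
\]
which is (b).

The description of $\fM_{\HK}$ follows from (P2) for the map $\fS\to W^0$ and from (P3). That of $\fM^{(0)}_{\dR}$ is (P4). Let $m\geq1$. By (P3) we have $R\Gamma_{\crys}(Y/B)\simeq(\phi\circ f_0)^*\fM$. Consider the $\sigma^{m-1}$-linear map $B\to\OK^\pi$ with $u\mapsto\pi^{p^{m-1}}$ and $z\mapsto0$, given on monoids by $(n,j)\mapsto p^mn$. The base change of $Y$ along this map is $\fX^{(m)}$, and its composite with $\phi\circ f_0$ sends $u$ to $\pi^{p^{m+1}}$. We conclude by crystalline base change \cite[Theorem 6.10]{Kato}.
\end{proof}

\section{An integral Hyodo--Kato inequality}

Let $\bH\subset K[[z]]$ be the ring of Hurwitz series $\sum_n h_nz^n/n!$ with $h_n\in\OK$. It is a $p$-adically complete local ring, stable under $d/dz$ and under termwise integration. If $h\in\bH$ has no constant term, then $h^j/j!\in\bH$ for all $j$. This follows by induction from $(h^j/j!)'=h'h^{j-1}/(j-1)!$.

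The next lemma is the integral form of Jensen's formula mentioned in the introduction.

\begin{lem}\label{lem:jensen}
Let $c\neq0$ lie in the maximal ideal of $\OK$, and let $f\in\OK[[u]]$ satisfy $f(0)\neq0$. Suppose that $f(c(1+z)^p)\in\gamma\bH$ for some $\gamma\in\OK$. Then there is an integer $j\geq0$ with
\[
j\,v_p(c)\leq v_p(f(0))\qquad\text{and}\qquad v_p(\gamma)\leq v_p(f(0))+v_p((pj)!).
\]
\end{lem}

\begin{proof}
Put $y=((1+z)^p-1)/p$. It lies in $\bH$ and is congruent to $z$ modulo $z^2K[[z]]$. Expand $f=\sum_jg_j(u-c)^j$ with $g_j\in\OK$. Then
\[
f(c(1+z)^p)=\sum_{j\geq0}\bigl(g_j\,c^jp^j\,j!\bigr)\,\frac{y^j}{j!}.
\]
The series $y^j/j!$ belongs to $\bH$ and has leading term $z^j/j!$. By induction on $j$, every coefficient $g_jc^jp^jj!$ is therefore divisible by $\gamma$. Since $v_p(p^jj!)=v_p((pj)!)$, we get
\[
v_p(\gamma)\leq v_p(g_jc^j)+v_p((pj)!)\qquad\text{for all } j.
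\]
On the other hand $f(0)=\sum_jg_j(-c)^j$, so $v_p(g_jc^j)\leq v_p(f(0))$ for some $j$. This $j$ has both properties.
\end{proof}

\begin{thm}\label{thm:ineq}
Let $\fM$ be an admissible complex. Then the conclusion of Theorem \ref{thm:A} holds for the torsion submodules of $H^i(\fM_{\HK})$ and $H^i(\fM^{(m)}_{\dR})$. Moreover, $\min(ea_j,p^{m+1})=\min(b_j,p^{m+1})$ for every $j$.
\end{thm}

\begin{proof}
Call a bounded complex of finite free modules over a local ring \emph{minimal} if its differentials vanish modulo the maximal ideal. Every perfect complex has a minimal representative. Two quasi-isomorphic minimal complexes are isomorphic, because a homotopy equivalence between them is bijective modulo the maximal ideal.

Let $(F,d)$ be a minimal complex over $\OK[[u]]$ representing $\fM\otimes_{W,\sigma^{m+1}}\OK$. Put $c=\pi^{p^{m+1}}$, and write $F(x)$ for the base change of $F$ along $u\mapsto x$. Then
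\[
F(0)\simeq\fM_{\HK}\otimes_{W,\sigma^m}\OK,\qquad F(c)\simeq\fM^{(m)}_{\dR}.
\]
These complexes have the same Betti numbers, so $d^{i-1}(0)$ and $d^{i-1}(c)$ have the same rank. For a complex of free $\OK$-modules, the torsion of $H^i$ is the torsion of the cokernel of $d^{i-1}$. By minimality, the non-zero elementary divisors of $d^{i-1}(0)$ are thus the $p^{a_j}$, and those of $d^{i-1}(c)$ are the $\pi^{b_j}$. In particular $r=r'$. The last assertion of the theorem holds because the two matrices are congruent modulo $c$.

Let $I_s\subset\OK[[u]]$ be the ideal of $s\times s$ minors of $d^{i-1}$. Its images under $u\mapsto0$ and $u\mapsto c$ are $(p^{A_s})$ and $(\pi^{B_s})$. There is a $\sigma^m$-linear ring map $B\to\bH$ with $u\mapsto\pi^{p^m}$ and $z\mapsto z$. Base change of condition (b) along this map shows that the complexes
\[
F(c)\otimes_{\OK}\bH\qquad\text{and}\qquad F(c(1+z)^p)
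\]
over $\bH$ are quasi-isomorphic. Both are minimal, so they are isomorphic and have the same ideals of minors. Hence $f(c(1+z)^p)\in\pi^{B_s}\bH$ for every $f\in I_s$.

Choose $f\in I_s$ with $v_p(f(0))=A_s$. Lemma \ref{lem:jensen} gives an integer $j$ with
\[
pj\leq eA_s/p^m\qquad\text{and}\qquad B_s/e\leq A_s+v_p((pj)!).
\]
This proves \eqref{eq:main}. The remaining inequalities of Theorem \ref{thm:A} follow from $v_p(n!)\leq n/(p-1)$.
\end{proof}

\section{Optimality for log prismatic $F$-crystals}\label{sec:crystals}

We use the following facts about the absolute log prismatic site of $\OK^\pi$, for which we refer to \cite[\S\S2 and 5]{DL}. The log prism $\fS$ covers the final object, and the face maps of its \v Cech nerve $\fS^{(\bullet)}$ are $(p,E)$-completely flat. The two maps $p_1,p_2\colon\fS\to\fS^{(1)}$ satisfy
\begin{equation}\label{eq:w}
p_2(u)=p_1(u)(1+w),\qquad w\in E\,\fS^{(1)},\qquad \phi(1+w)=(1+w)^p.
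\end{equation}

By a perfect $F$-crystal we mean a crystal of perfect complexes on this site, together with an isomorphism to its Frobenius pullback after inverting the prismatic ideal. Its value $\fM$ on $\fS$ is admissible. Indeed, (a) holds by Remark \ref{rmk:betti}, and (b) holds because $f_0$ and $f_1$ are two morphisms between the same two objects of the site. The Hyodo--Kato and de Rham specializations of the crystal are $\fM_{\HK}$ and $\fM^{(0)}_{\dR}$.

Call an open ideal $I\subset\fS$ \emph{invariant} if $p_1(I)$ and $p_2(I)$ generate the same ideal of $\fS^{(1)}$. The ideals $(p,E)^n$ and $(p^n,u)$ are invariant. By flatness, so is the intersection of two invariant ideals. If $I$ is invariant, then $\fS/I$ descends to a perfect crystal. This crystal vanishes after inverting $E$, so it is an $F$-crystal.

\begin{lem}\label{lem:core}
For an open ideal $J\subset\fS$, the ideal
\[
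J^\circ=\{f\in\fS\ :\ p_2(f)\in p_1(J)\,\fS^{(1)}\}
\]
is open, invariant and contained in $J$.
\end{lem}

\begin{proof}
The codiagonal $\fS^{(1)}\to\fS$ shows that $J^\circ\subset J$. Choose $n$ with $(p,E)^n\subset J$. Then $(p,E)^n\subset J^\circ$, and modulo $(p,E)^n$ the \v Cech nerve is a flat groupoid $G\rightrightarrows U$ of affine schemes. Let $Z\subset U$ be defined by $J$. The orbit map $g\colon Z\times_UG\to U$ is affine and $G$-equivariant. By flatness, the kernel of $\sO_U\to g_*\sO$ is a $G$-equivariant ideal. This kernel is $J^\circ/(p,E)^n$.
\end{proof}

From now on in this section, $\OK=W$ and $\pi=p$.

\begin{lem}\label{lem:pd}
Let $J=(p^b,u-p^p)$. In $\fS^{(1)}/p_1(J)$, the element $w^j$ is divisible by $p^jj!$ for every $j$.
\end{lem}

\begin{proof}
Let $D$ be the $p$-completed base change of $p_1\colon\fS\to\fS^{(1)}$ along $f_0$. It is a $p$-torsion free $\delta$-ring, and $w\in f_0(E)D=pD$. Put $y=w/p$. By \eqref{eq:w},
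\[
\phi(y)=\frac{(1+py)^p-1}{p}\in pD,
\]
so $y^p\in pD$. In a $p$-torsion free $\delta$-ring over $\Z_{(p)}$ this implies that $y^j/j!\in D$ for all $j$ \cite[Lemma 2.35]{BhS}. Now base change along the $\sigma^{-1}$-linear map $B\to W/p^b$ with $u\mapsto p$ and $z\mapsto0$. Its composite with $f_0$ is the projection $\fS\to\fS/J$, so $D$ becomes $\fS^{(1)}/p_1(J)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Assume (1). Theorem \ref{thm:ineq} gives $b\leq a+v_p(a!)$ and $\min(a_j,p)=\min(b_j,p)$ for all $j$. If $a<p$ or $b<p$, the latter equalities force $a=b$. This proves (2).

Assume (2). If $a=b$, take the structure sheaf modulo $p^a$. Otherwise let $J=(p^b,u-p^p)$, and consider the invariant open ideal
\[
I=J^\circ\cap(p^a,u).
\]
Put $j=\lfloor a/p\rfloor$ and
\[
f=p^{a-pj}(u-p^p)^j,\qquad g=p^{b-p}u.
\]
Both elements lie in $(p^a,u)$. Modulo $p_1(J)$ we have $p_2(g)=p^b(1+w)=0$ and $p_2(f)=p^aw^j$. The latter vanishes by Lemma \ref{lem:pd}, since
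\[
a+v_p(p^jj!)=a+v_p(a!)\geq b.
\]
So $f,g\in I$. The image of $I$ under $u\mapsto0$ is contained in $(p^a)$ and contains $f(0)=\pm p^a$. Its image under $u\mapsto p^p$ is contained in $(p^b)$ and contains $g(p^p)=p^b$. Hence the two specializations of $\fS/I$ have $H^0$ isomorphic to $W/p^a$ and to $W/p^b$.
\end{proof}

\section{Kuga--Sato varieties with unequal torsion}\label{sec:example}

In this section $k$ is algebraically closed, and $T=\Spec W[[t]]$ carries the log structure defined by $t$. We construct a semistable family over $T$, together with a torsion class on its fiber at $t=0$ which does not deform.

\subsection{Horizontal sections on a modular curve}
Let $S\simeq\P^1_W$ be a connected component of the compactified modular curve of full level $3$, or of full level $4$ if $p=3$. Let $\sE\to S$ be the universal generalized elliptic curve \cite{DR}. Its fibers over the cusps are split polygons with three or four sides. Near a node it has the equation $\xi\eta=q$, where $q$ is a parameter at the cusp.

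The relative log de Rham cohomology sheaves of $\sE/S$ are $\sO_S$, $\sH$ and $\sO_S$. Here $\sH$ is a vector bundle of rank two with a log connection $\nabla$, and its Hodge line bundle $\underline\omega\subset\sH$ has positive degree. Fix one cusp, and let $q$ be its Tate parameter. Over $W[[q]]$ there is a basis $e_0,e_1$ of $\sH$ such that $e_1$ spans $\underline\omega$ and
\[
\nabla_{q\partial_q}e_1=e_0,\qquad \nabla_{q\partial_q}e_0=0
\]
(see \cite[Appendix 1]{Katz}). In the induced basis of a symmetric power of $\sH$ we therefore have
\[
\nabla_{q\partial_q}=q\partial_q+N,\qquad N=e_0\,\partial/\partial e_1,
\]
and $N$ is nilpotent. Choose a coordinate $x$ on $S$ with $q=x\,g(x)$, where $g\in1+xW[[x]]$.

\begin{lem}\label{lem:section}
Let $c\geq1$. There are an integer $r\geq1$ and a global horizontal section $s$ of $\sF/p^c$, where $\sF=\Sym^r\sH$, with the following properties.
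\begin{enumerate}
\item $\sF$ is a horizontal direct summand of $\sH^{\otimes r}$.
\item $s$ vanishes along all the cusps.
\item $s\equiv q^p\,\mathbf v \bmod q^{p+1}$, for a constant vector $\mathbf v$ one of whose coordinates is a unit.
\end{enumerate}
\end{lem}

\begin{proof}
Put $a=p^c-1$ and
\[
\mathbf v_0=\sum_{j=0}^{a}\frac{(-p)^j}{j!}\,e_0^{a-j}e_1^j .
\]
Then $(p+N)\mathbf v_0=p\frac{(-p)^a}{a!}e_1^a$. Since $v_p(a!)=\frac{a}{p-1}-c\leq a-c$, the formal section $q^p\mathbf v_0$ of $\Sym^a\sH/p^c$ is horizontal.

The ring $(W/p^c)[x]_{(p,x)}$ is finite over the corresponding local ring of $(W/p^c)[x^{p^c}]$, and $\nabla$ is linear over this subring. So the kernel of $\nabla$ commutes with completion. It follows that there is a horizontal section $s_0$ of $\Sym^a\sH/p^c$, defined on an open neighborhood $U$ of our cusp in $S\otimes W/p^c$, with $s_0\equiv q^p\mathbf v_0\bmod q^{p+1}$. We may assume that $U$ contains no other cusp.

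Choose a section $h_0$ of a power of $\underline\omega$ whose reduction modulo $p$ vanishes on the complement of $U$, but not at our cusp. Choose also a section $h_1$ of $\underline\omega$ which is invertible at our cusp. Let $h=h_0^{j_0}h_1^{j_1}$, where $j_0$ is large and $j_1$ is such that $h$ is a section of $\underline\omega^{p^l-1}\subset\Sym^{p^l-1}\sH$ for some $l$. By the Leibniz rule, $h^{p^c}$ is horizontal modulo $p^c$. Hence $s=h^{p^c}s_0$ is a horizontal section of $\Sym^r\sH/p^c$, where
\[
r=a+p^c(p^l-1)=p^{c+l}-1.
\]
As $j_0$ is large, $s$ extends to a global section satisfying (2). Property (3) holds with $\mathbf v$ a unit multiple of $e_1^{r-a}\mathbf v_0$. Finally, all the binomial coefficients $\binom rj$ are prime to $p$. So the symmetric tensors in $\sH^{\otimes r}$ map isomorphically onto $\sF$, which gives (1).
\end{proof}

\subsection{The family}
We pull $\sE$ back to a degenerating curve of genus one.

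\begin{const}\label{const:C}
Let $P$ be an elliptic curve over $W$ with ordinary reduction. Choose a morphism $R\colon P\to\P^1_W$ of degree two which is \'etale over $0$ and $\infty$. Let $n_1,n_2\in P(W)$ be its poles. The function $y=1/R$ is a local parameter at each $n_j$.

Let $C$ be the blow-up of $P\times T$ along $\{n_1,n_2\}\times\{t=0\}$. It is a nodal curve over $T$, and its fiber at $t=0$ is $S_1\cup P\cup S_2$. The function
\[
x=tR
\]
defines a morphism $C\to S$, which maps each exceptional curve $S_j$ isomorphically onto $S$. At the node $S_j\cap P$, the curve $C$ has the equation $xy=t$. The pullback of the cuspidal divisor of $S$ is the reduced divisor $P+\Sigma$, where $\Sigma$ is finite \'etale over $T$ and avoids the nodes. We give $C$ the log structure defined by $\{t=0\}\cup\Sigma$. Let
\[
\sZ=C\times_S\sE\times_S\dots\times_S\sE\qquad(r\text{ factors }\sE),
\]
with the fiber product log structure.
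\end{const}

\begin{lem}\label{lem:model}
There is a projective morphism $\nu\colon\sX\to\sZ$ with the following properties.
\begin{enumerate}
\item Locally for the \'etale topology, $\sX$ is \'etale over $W[[t]][w_1,\dots,w_{r+2}]/(w_1\cdots w_l-t)$, and the pullback $D$ of $\Sigma$ is defined by $w_{l+1}\cdots w_{l'}$ for some $l'\geq l$.
\item For the log structure defined by $\{t=0\}\cup D$, the map $\nu$ is log \'etale. Moreover $R\nu_*\sO=\sO$ after any base change on $T$.
\end{enumerate}
\end{lem}

\begin{proof}
We follow de Jong's procedure \cite[3.5--3.6]{dJ}. Starting from $Y_0=C$, we construct schemes $Y_j$ which are flat with reduced fibers over $C$ and have a local form as in (1). The nodal curve $Y_j\times_S\sE$ over $Y_j$ has the equation
\[
\xi\eta=\prod_{i\in J}w_i
\]
near a node, for some set $J$ of boundary coordinates. We blow up, one after another, the strict transforms of all the irreducible components of its boundary.

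Near a node, such a component is either a Cartier divisor or, after exchanging $\xi$ and $\eta$ if necessary, is defined by $(\xi,w_i)$ with $i\in J$. Here we use that the two branches over $w_i=0$ lie on different components, as the polygons have at least three sides. The two charts of the blow-up of $(\xi,w_i)$ are
\[
\xi'\eta=\prod_{i'\in J\setminus\{i\}}w_{i'}\qquad\text{and}\qquad \xi\eta'=w_i.
\]
So each step is a log blow-up without exceptional divisor, and it produces a nodal curve over $Y_j$ of the same type. On the fibers it replaces some nodes by projective lines, so it preserves the derived direct image of $\sO$ universally. At the end every boundary component is Cartier, which forces $|J|=1$ at every node. We call the result $Y_{j+1}$. Finally we take $\sX=Y_r$, and we let $\nu$ be the composite of the base changes of these blow-ups.
\end{proof}

From now on $\sX$ carries only the log structure defined by $t$. It is a projective semistable family over $T$ of relative dimension $r+1$. Let $(F,d)$ be a bounded complex of finite free $W[[t]]$-modules representing $R\Gamma(\sX,\omega^*_{\sX/T})$. For every $W[[t]]$-algebra $A$, the complex $F\otimes A$ computes the log de Rham cohomology of $\sX_A$.

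By Lemma \ref{lem:model}(2) and the K\"unneth formula, the relative log de Rham cohomology of $(\sX_A,D_A)$ over $C_A$ is the $r$-th tensor power of that of $\sE$. Its part of degree $r$ has the pullback of $\sF$ as a horizontal direct summand. Allowing log poles along $D$ and projecting to this summand, we obtain a map
\begin{equation}\label{eq:edge}
\varepsilon_A\colon H^r(F\otimes A)\longrightarrow H^0(C_A,\sF)^{\nabla=0},
\end{equation}
which is natural in $A$.

\subsection{A class which does not deform}
Fix an integer $n\geq c$ and a non-zero element $\tau$ of the maximal ideal of $\OK$. Put
\[
V=\OK/p^n,\qquad A=V[[\lambda]].
\]
We make $A$ a $W[[t]]$-algebra by $t\mapsto\tau\lambda$, so that $t$ acts as zero on $V=A/\lambda$.

By Lemma \ref{lem:section}(2), the section $p^{n-c}s$ on $S_1$ extends by zero to a horizontal section $\tilde s$ of $\sF(-\Sigma)$ on $C_V=(S_1\cup P\cup S_2)_V$.

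\begin{lem}\label{lem:class}
There is a class $\alpha\in H^r(F\otimes V)$ with $\varepsilon_V(\alpha)=\tilde s$.
\end{lem}

\begin{proof}
Let $\epsilon_j$ be the endomorphism of $\sZ$ over $C$ which replaces the $j$-th elliptic coordinate by the zero section. The idempotent $\epsilon=\prod_j(1-\epsilon_j^*)$ kills the relative log de Rham cohomology of $\sZ/C$ in degrees less than $r$, and its image in degree $r$ is $\sH^{\otimes r}$.

Let $\mathcal K$ be the summand cut out by $\epsilon$ in the derived direct image of $\omega^*_{\sZ_V/V}(-\Sigma)$ on $C_V$. The filtration defining the Gauss--Manin connection shows that $\mathcal K$ has no cohomology sheaves in degrees less than $r$. It also shows that the cohomology sheaf of degree $r$ is the kernel of $\nabla$ on $\sH^{\otimes r}(-\Sigma)$. Hence $\tilde s$ defines a class in $H^r(\sZ_V,\omega^*_{\sZ_V/V}(-\Sigma))$. Let $\alpha$ be its image under $\nu^*$ followed by the natural map $\omega^*_{\sX/T}(\log D)(-D)\to\omega^*_{\sX/T}$.
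\end{proof}

\begin{lem}\label{lem:obstruction}
Let $\beta\in\OK$. If $\beta\alpha$ lifts to $H^r(F\otimes A)$, then $\beta\tau^p\in p^c\OK$.
\end{lem}

\begin{proof}
Put $A_1=A/\lambda^{p+1}$, so that $t^{p+1}=0$ in $A_1$. By \eqref{eq:edge}, there is a horizontal section $s'$ of $\sF$ on $C_{A_1}$ which reduces to $\beta\tilde s$ modulo $\lambda$.

We first expand $s'$ at the node $S_j\cap P$. Put $y'=y/g(x)$, so that $qy'=t$. There is a unique expansion
\[
s'=\sum_{i\geq0}\mathbf w_iq^i+\sum_{i>0}\mathbf w_{-i}\,y'^i,
\]
where the $\mathbf w_i$ are vectors with entries in $A_1$. Horizontality means that $(i+N)\mathbf w_i=0$ for all $i\in\Z$. As $N$ is nilpotent, $\mathbf w_i=0$ unless $p$ divides $i$.

Now pass to $A_1((y))$, where $x=t/y$. There $q^p=t^py^{-p}$, and $q^i=0$ for $i>p$. For $i\geq p$, the element $y'^i=y^ig(t/y)^{-i}$ lies in $A_1[[y]]$. So the polar part of $s'$ at $n_j$ is
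\[
\tau^p\lambda^p\,\mathbf w_p\,y^{-p},
\]
which depends only on $\mathbf w_p$ modulo $\lambda$. This reduction is $\beta p^{n-c}\mathbf v$ for $j=1$, and it is zero for $j=2$.

On the open subscheme $(P\setminus\{n_1,n_2\})_{A_1}$ of $C_{A_1}$, the function $x=tR$ is nilpotent. So the basis $e_0,e_1$ is defined on all of this subscheme, and the coordinates of $s'$ are regular functions there. Choose a coordinate in which $\mathbf v$ is a unit, and take its coefficient of $\lambda^p$. We obtain a regular function $G$ on $(P\setminus\{n_1\})_V$ with polar part $\gamma y^{-p}$ at $n_1$, where $\gamma$ is a unit multiple of $\beta p^{n-c}\tau^p$.

Let $\sum_{i\geq1}h_iy^i\,dy/y$ be the expansion at $n_1$ of a generator of the invariant differentials of $P$. Then $h_1$ is a unit. Since $P_k$ is ordinary, the Cartier operator multiplies this differential by a non-zero scalar, so $h_p$ is a unit too. The residue theorem, applied to $G$ times this differential, gives $\gamma h_p=0$ in $V$. Hence $\gamma=0$, as claimed.
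\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Take $\tau=\pi^{p^m}$, and choose $c$ with $ec-p^{m+1}\geq\delta$. Let $r$, $\sX$ and $F$ be as above.

For $\mu\in k^\times$, let $\fX_\mu$ be the base change of $\sX$ along the $\sigma^{-m}$-linear map $W[[t]]\to\OK$ with $t\mapsto[\mu^{1/p^m}]\pi$. It is projective and semistable, of relative dimension $r+1$. The fiber of $\sX$ at $t=0$, twisted by $\sigma^{-m}$, lifts the special fiber of $\fX_\mu$ to $W^0$. The $W$-linear base change along $t\mapsto[\mu]\tau$ lifts $\fX_\mu^{(m)}$ to $\OK^\pi$. By \cite[Theorem 6.4]{Kato} we get
\[
\sigma^{m*}R\Gamma_{\HK}(\fX_\mu)\simeq F(0),\qquad R\Gamma_{\dR}^{(m)}(\fX_\mu)\simeq F([\mu]\tau).
\]
By Remark \ref{rmk:betti} and Proposition \ref{prop:geom}, these complexes have the same Betti numbers. So the cokernels of $d^r(0)$ and $d^r([\mu]\tau)$ have the same rank $\rho$.

Let $\Lambda$ be the discrete valuation ring $\OK[[\lambda]]_{(\pi)}$. If $f(t)$ is a minor of $d^r$, the coefficients of $f(\tau\lambda)$ tend to zero. For all but finitely many $\mu$, the valuation of $f([\mu]\tau)$ is therefore the valuation of $f(\tau\lambda)$ in $\Lambda$. Fix a $\mu$ for which this holds for every minor, and put $\fX=\fX_\mu$. Then $d^r([\mu]\tau)$ has the same elementary divisors as $d^r(\tau\lambda)$ over $\Lambda$.

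Choose $n\geq c$ so large that $p^n$ kills the torsion of the two cokernels above. Let $Q$ be the cokernel of $d^r\otimes A$. Then
\[
\length(Q/\lambda)=en\rho+e\,\ell^{r+1}_{\HK},\qquad
\length_\Lambda(Q\otimes\Lambda)=en\rho+\ell^{r+1,(m)}_{\dR}.
\]
Every finitely generated $A$-module $M$ satisfies
\[
\length(M/\lambda)-\length(M[\lambda])=\length_\Lambda(M\otimes\Lambda),
\]
since both sides are additive and they agree for $M=k$ and $M=k[[\lambda]]$. Hence
\[
e\,\ell^{r+1}_{\HK}-\ell^{r+1,(m)}_{\dR}=\length(Q[\lambda]).
\]
The module $Q[\lambda]$ contains $H^{r+1}(F\otimes A)[\lambda]$, which is the cokernel of $H^r(F\otimes A)\to H^r(F\otimes V)$. By Lemma \ref{lem:obstruction}, the class $\alpha$ generates in this cokernel a submodule of length at least $ec-p^{m+1}\geq\delta$. This proves the theorem, in relative dimension $r+1$.
\end{proof}

\begin{rmk}\label{rmk:gap}
Take $\OK=W$ and $\pi=p$. In \cite[Lemma 3.5]{BS}, the de Rham complex of the Frobenius twist of a log polynomial algebra is identified with a base change along $\sigma$. The proof of \cite[Theorem 3.7]{BS} needs this identification to be natural for all morphisms of charts. Let $t$ denote the generator of the base monoid, and consider a morphism which sends a log variable $x$ to $ty$. Its Frobenius twist sends $x$ to $t^py$. These two morphisms lift to $x\mapsto py$ and $x\mapsto p^py$, whereas base change along $\sigma$ leaves the first lift unchanged. So the required naturality does not follow. Over $W^0$ both lifts are zero, and the difficulty does not arise.
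\end{rmk}

\end{document}
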